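\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb R}\newcommand{\Q}{\mathbb Q}\newcommand{\Z}{\mathbb Z}\newcommand{\A}{\mathbb A}
\newcommand{\g}{\mathfrak g}\newcommand{\h}{\mathfrak h}\newcommand{\rr}{\mathfrak r}
\newcommand{\vv}{\mathfrak v}\newcommand{\mm}{\mathfrak m}\newcommand{\nn}{\mathfrak n}\newcommand{\ww}{\mathfrak w}
\newcommand{\cE}{\mathcal E}\newcommand{\cF}{\mathcal F}\newcommand{\cO}{\mathcal O}\newcommand{\cB}{\mathcal B}
\newcommand{\Ent}{\operatorname{Ent}}\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\vol}{\operatorname{vol}}\newcommand{\Ad}{\operatorname{Ad}}\newcommand{\ad}{\operatorname{ad}}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Prop}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{Def}[Theorem]{Definition}
\newtheorem{example}[Theorem]{Example}
\numberwithin{equation}{section}

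\begin{document}
\title[Optimal Diophantine approximation]{Optimal Diophantine approximation on isotropy irreducible varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Khintchine and Jarn\'ik theorems with the optimal exponent for rational and $S$-integral points on affine homogeneous varieties, provided that, at the places of approximation, the noncompact part of the stabilizer acts irreducibly on the tangent space. This covers the irreducible symmetric varieties whose stabilizer is semisimple without compact factors. The results are unconditional and do not depend on the size of any spectral gap. Under the same hypothesis, we show that a closed orbit of volume $V$ and codimension $d$ in a homogeneous space of finite volume is almost dense at the scale $V^{-1/d+\epsilon}$, which is best possible. Both results come from an entropy argument showing that an invariant point process on such a variety cannot form clusters.
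\end{abstract}
\maketitle

\section{Introduction}

The rational points of $\R^d$ are as well spread as their number permits. Given a nonincreasing function $\psi$, consider the vectors $x$ for which $\|x-p/q\|\le\psi(q)/q$ has infinitely many solutions. When $\sum_q\psi(q)^d$ converges, they form a null set by the Borel--Cantelli lemma, and Khintchine proved that otherwise they have full measure. Jarn\'ik proved that the equally elementary upper bound for the Hausdorff dimension of this set is also attained.

Lang \cite[p.~189]{Lang} asked for a similar theory for the rational points of a homogeneous variety. Ghosh, Gorodnik and Nevo \cite{GGN1,GGN2} developed one for homogeneous varieties of almost simple groups. Their exponents involve the distance from temperedness of an automorphic representation. In higher rank the resulting loss is often large, and the Ramanujan conjecture would not remove it. The purpose of this paper is to remove it for a large class of varieties.

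\vspace{0.2cm}

Let $K$ be a number field and ${\rm X}$ a closed $K$-subvariety of affine $n$-space. Suppose that a connected almost $K$-simple group ${\rm G}$ acts linearly on this space and transitively on ${\rm X}$. There is no loss in assuming that ${\rm G}$ is simply connected, and we do so. The stabilizers are reductive, because ${\rm X}$ is affine. Put
$$
\|x\|_v=\max_i|x_i|_v,\qquad \hgt(z)=\prod_v\max(1,\|z\|_v).
$$
Let $S$ be a finite nonempty set of places, $T\supset S$ an arbitrary set of places, and $O_T$ the ring of $T$-integers. We approximate points of $\prod_{v\in S}{\rm X}(K_v)$ by points of ${\rm X}(O_T)$. This includes approximation by all of ${\rm X}(K)$. The product is a finite union of open orbits of $G_S=\prod_{v\in S}{\rm G}(K_v)$. We fix one orbit $\cO=G_Sx^0$, with an invariant measure $m$. A subset of $\cO$ is called bounded if it is relatively compact.

Let $\Psi=(\psi_v)_{v\in S}$ be nonincreasing functions $\R^+\to(0,1]$. A point $x\in\cO$ is \emph{$\Psi$-approximable} if infinitely many $z\in{\rm X}(O_T)$ satisfy
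$$
\|x_v-z\|_v\le\psi_v(\hgt(z)),\qquad v\in S.
$$
Let $\mathcal W(\Psi)$ be the set of such points. Put $\psi_S=\prod_v\psi_v^{r_v}$, where $r_v=2$ at complex places and $r_v=1$ elsewhere. By the Borel--Cantelli lemma, $\mathcal W(\Psi)$ is null if
\begin{equation}\label{eq:conv}
\sum_{z\in{\rm X}(O_T)\cap D}\psi_S(\hgt(z))^{\dim{\rm X}}<\infty\quad\text{for all bounded }D\subset\cO.
\end{equation}
In the other direction, \cite[Th.~1.6]{GGN2} gives full measure if the series diverges with $\dim{\rm X}$ replaced by an exponent
\begin{equation}\label{eq:ggn}
\alpha>\frac{\mathfrak a({\rm X})}{\mathfrak a({\rm G})}\cdot\frac{\mathfrak q}{2}\cdot\dim{\rm X}.
\end{equation}
Here $\mathfrak a(\cdot)$ is the growth exponent of the rational points under consideration, and $\mathfrak q\ge2$ is an integrability exponent of the automorphic spectrum of ${\rm G}$. We shall replace \eqref{eq:ggn} by $\alpha>\dim{\rm X}$ under the following hypothesis.

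\begin{Def}
Let $\h$ be a reductive subalgebra of a Lie algebra $\g$ over a local field, and let $\h^+$ be the sum of its isotropic (that is, noncompact) simple ideals. We say that \emph{condition} (I) holds if $\dim\g/\h\ge2$ and $\h^+$ acts irreducibly on $\g/\h$. The orbit $\cO$ satisfies (I) if, for every $v\in S$, this holds for the stabilizer of $x^0_v$ in the Lie algebra of ${\rm G}(K_v)$.
\end{Def}

Suppose that ${\rm G}$ is absolutely almost simple and ${\rm X}$ is a symmetric variety with semisimple stabilizer. Then the isotropy representation is absolutely irreducible, so (I) holds whenever the stabilizer has no compact factor over $K_v$. For the orbit of a rational point this is so at all but finitely many places. There are also many nonsymmetric examples \cite{Wolf}.

\begin{example}
Let $n\ge3$, and let ${\rm X}$ be the variety of symmetric $n\times n$ matrices of determinant one, with ${\rm G}={\rm SL}_n$. Let $\cO\subset{\rm X}(\R)$ consist of the matrices of a given indefinite signature. By Siegel's mass formula, the points of ${\rm X}(\Z[1/p])$ in a large bounded subset of $\cO$ have growth exponent $n(n-1)/2$, while $\dim{\rm X}=(n-1)(n+2)/2$. Our results show that
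$$
\|x-z\|\le\hgt(z)^{-\tau},\qquad z\in{\rm X}(\Z[1/p]),
$$
has infinitely many solutions for almost every $x\in\cO$ if $\tau<\frac n{n+2}$. If $\tau>\frac n{n+2}$, the set of such $x$ has Hausdorff dimension exactly $\frac{n(n-1)}{2\tau}$. Here $\mathfrak q=2(n-1)$, and \eqref{eq:ggn} gives full measure only for $\tau<\frac n{(n+2)(n-1)}$.
\end{example}

Call $\psi$ \emph{regular} if $\psi(2t)\gg\psi(t)$. Our analogue of Khintchine's theorem is the following.

\begin{Theorem}\label{th:K}
Suppose that $\cO$ satisfies {\rm(I)} and that the $\psi_v$ are regular. If, for some bounded $D\subset\cO$ and some $\alpha>\dim{\rm X}$,
$$
\sum_{z\in{\rm X}(O_T)\cap D}\psi_S(\hgt(z))^\alpha=\infty,
$$
then $\mathcal W(\Psi)$ has full measure in $\cO$.
\end{Theorem}

By \eqref{eq:conv}, the number $\dim{\rm X}$ cannot be lowered. For the analogue of Jarn\'ik's theorem, take all $\psi_v$ equal to one function $\psi$, and put $d_S=\sum_{v\in S}r_v\dim{\rm X}$.

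\begin{Theorem}\label{th:J}
Suppose that $\cO$ satisfies {\rm(I)} and that $\psi$ is regular. If $\sum_{z\in{\rm X}(O_T)\cap D}\psi(\hgt(z))^\alpha=\infty$ for some bounded $D\subset\cO$ and some $\alpha\in(0,d_S)$, then $\mathcal W(\psi)$ has Hausdorff dimension at least $\alpha$ in every nonempty open subset of $\cO$.
\end{Theorem}

If this series converges for all $D$, the dimension is at most $\alpha$, so Theorem \ref{th:J} is sharp. Both theorems follow from a statement about a single scale. Let $N_D(h)$ be the number of $z\in{\rm X}(O_T)\cap D$ with $\hgt(z)\le h$.

\begin{Theorem}\label{th:cover}
Suppose that $\cO$ satisfies {\rm(I)}. Given bounded sets $D,D'\subset\cO$ and $\epsilon>0$, there are $c,C>0$ with the following property. Let $N=N_D(h)$ be sufficiently large, and let $\delta_v\in(0,1]$ satisfy
$$
\prod_{v\in S}\delta_v^{r_v\dim{\rm X}}\ge N^{-1+\epsilon}.
$$
Then for all $x\in D'$ outside a set of measure at most $N^{-c}$, there is $z\in{\rm X}(O_T)$ with $\hgt(z)\le Ch$ and $\|x_v-z\|_v\le\delta_v$ for all $v\in S$.
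\end{Theorem}

Outside the tempered range, optimal exponents have previously come from special structure. Diagonal flows control the rational points on projective quadrics \cite{FKMS} and flag varieties \cite{dS}, and theta series were used for spheres \cite{Sar}. Automorphic density theorems give the optimal exponent for forms of ${\rm SL}_2$ \cite{FGN}, and for the ${\rm SL}_n(\Z[1/p])$-orbit of almost every point of ${\rm SL}_n(\R)/{\rm SO}_n(\R)$ \cite{JK,AJ}. The last result does not apply to a given rational base point.

Our method is not arithmetic, and it applies to every lattice.

\begin{Theorem}\label{th:orbit}
Let $\Gamma$ be a lattice in a connected noncompact simple real linear group $G$. Let $H$ be a closed connected subgroup, reductive in $G$ and satisfying {\rm(I)}, and put $d=\dim G/H$. For every $\epsilon>0$ there is $c>0$ such that, if $Y\subset G/\Gamma$ is a closed $H$-orbit of sufficiently large finite volume, then the points at distance more than $\vol(Y)^{-1/d+\epsilon}$ from $Y$ form a set of measure at most $\vol(Y)^{-c}$.
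\end{Theorem}

The $\delta$-neighbourhood of $Y$ has measure $O(\delta^d\vol(Y))$, so $1/d$ is best possible. For instance, in a hyperbolic $n$-manifold of finite volume, $n\ge3$, the tangent hyperplanes of a totally geodesic hypersurface of volume $V$ come within $V^{-1/n+\epsilon}$ of most tangent hyperplanes. Closed orbits are known to equidistribute \cite{MS}, with a polynomial rate in congruence quotients \cite{EMV,Wie}, but those rates have small exponents that depend on a spectral gap.

We do not reach the endpoint $\alpha=\dim{\rm X}$ in Theorem \ref{th:K}, and we do not treat compact stabilizers or reducible isotropy representations. Regularity of $\psi_v$ serves only to absorb the constant $C$ of Theorem \ref{th:cover}.

\vspace{0.2cm}

A random translate of the set of rational points of bounded height is an invariant point process on $\cO$. Seen from one of its points, the process is invariant under the stabilizer, so it has as many points in a small ball as in a stretched box of the same volume. We deduce that its dimension at almost every scale is either zero or full, and that it cannot return to being full at a finer scale. Hence it is full until the points are exhausted (Theorem \ref{th:cluster}). A spectral gap, of any size, is used only afterwards, to pass from covering a set of measure $N^{-o(1)}$ to covering nearly everything.

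Several ideas come from elsewhere. Raising a transversal dimension and then applying a spectral gap is the scheme of Lindenstrauss and Mohammadi \cite{LM}. Lemma \ref{l:semi} and inequality \eqref{eq:slice} are entropy versions of the subcritical projection and multislicing estimates of B\'enard and He \cite{BH} and Lin \cite{Lin}. Our tight subspaces correspond to the critical subspaces of \cite{BCCT}. Proposition \ref{p:dich} combines conditional copies in the manner of Katz and Tao \cite{KT}, von Staudt's construction of ring operations, and Kaufman's energy argument \cite{Kau}. Lemma \ref{l:sep} is a Margulis function argument, as in \cite{MO,SS}.

\section{Notation}

Let $F$ be $\R$ or $\Q_p$. In Sections \ref{s:pp}--\ref{s:cl} we fix a pair $H\subset G$ satisfying (I). It is either a pair of real groups as in Theorem \ref{th:orbit}, or consists of ${\rm G}(K_v)$ and a stabilizer, regarded as Lie groups over $F$. Put $X=G/H$, with base point $x^0$ and invariant measure $m$. Fix an $H$-invariant complement $\rr$ to $\h$ in $\g$, and put $d=\dim_F\rr$. Irreducibility over $K_v$ implies irreducibility over $F$, because an invariant $F$-subspace $W$ equals $\h^+W$ and so is $K_v$-stable.

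Let $H^+\subset H$ be the image of the $F$-points of the simply connected group with Lie algebra $\h^+$. Choose an $F$-cocharacter $\lambda$ of that group which is nontrivial in every simple factor. Let $E_1,\dots,E_k$ be its weight spaces in $\rr$, with dimensions $m_j$, projections $P_j$, and integer weights $\chi_1>\dots>\chi_k$. Then $k\ge2$ and
\begin{equation}\label{eq:mean}
\textstyle\sum_jm_j\chi_j=0.
\end{equation}
Put $W_j=E_1+\dots+E_j$ and $W_j'=E_{j+1}+\dots+E_k$. Let $a_s=\lambda(t)$, where $|t|\asymp e^s$.

We use the maximum norm for a basis of weight vectors, and put $B(L)=\{w\in\rr:\|w\|\le e^{-L}\}$. The map $w\mapsto\exp(w)x^0$ is an $H$-equivariant chart near $0$. We fix $R_0$ so that $B(R_0)$ lies well inside it.

A \emph{box} is a set $A=\{\sum t_ie_i:|t_i|\le\rho_i\}$, where $(e_i)$ is any basis of $\rr$. Its volume is $|A|$. Translates of $A$ tile $\rr$, and we call the tiles \emph{$A$-cells}. Radii are tacitly rounded to powers of $2$ or $p$, so that tilings in a common basis are nested. This affects only $O(1)$ terms. For a random vector $x$, the Shannon entropy of its $A$-cell given a $\sigma$-algebra $\cF$ is denoted by $\Ent_A(x|\cF)$.

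\section{Invariant point processes}\label{s:pp}

Let $G$ act on a standard probability space $(\Upsilon,\mu)$, preserving $\mu$. A \emph{point process} is a measurable equivariant map $\omega$ from $\Upsilon$ to locally finite subsets of $X$, such that $\int|\omega(y)\cap D|\,d\mu=V\,m(D)$ for all Borel sets $D$. The \emph{intensity} $V$ is assumed finite and positive. Disintegration over $X$ gives an $H$-invariant probability measure $\nu$ on $\{y:x^0\in\omega(y)\}$, the \emph{Palm measure}, such that
\begin{equation}\label{eq:palm}
\int\sum_{x\in\omega(y)}f(y,x)\,d\mu(y)=V\int_{G/H}\int f(gy,gx^0)\,d\nu(y)\,dm(gH).
\end{equation}
For $A\subset\rr$ in the chart, put
$$
N(A)(y)=|\omega(y)\cap\exp(A)x^0|,\qquad N(L)=N(B(L)).
$$
Then $N(A)(h^{-1}y)=N(hA)(y)$ for $h\in H$, provided $hA$ is also in the chart.

\begin{Theorem}\label{th:cluster}
There is $C_0=C_0(G,H)$ with the following property. Let $R\ge R_0$ and $\epsilon>0$, and let $M$ be sufficiently large in terms of $R$ and $\epsilon$. Then for every point process and every $L\ge R$,
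$$
\nu\big(N(L)>M^\epsilon\max(1,Me^{-dL})\big)\le C_0\,\nu\big(N(R)>M\big)+\epsilon.
$$
\end{Theorem}

For compact $H$ this is false, since one can replace every point of a process by a small cluster. The proof is given in Section \ref{s:cl}. Here we express the counts $N(A)$ as entropies, and show that the points are polynomially separated.

Let $R\ge R_0$. Choose independently $y$ according to $\nu$, and $x\in B(R)$ according to $m$ (in the chart). Let $\cF$ be the $\sigma$-algebra generated by $y'=\exp(x)y$. By \eqref{eq:palm}, given $\cF$ the point $x$ is uniformly distributed on the finite set $\omega(y')\cap B(R)$. Call a box $A$ \emph{admissible} if $B(L+R)\subset A\subset B(L)$ for some $L\ge R$.

\begin{Lemma}\label{l:cells}
Let $A,A'$ be admissible boxes, and let $\cE\subset\Upsilon$ with $\nu(\cE)>0$. The following hold, with constants depending only on $(G,H)$.
\begin{enumerate}
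\item[(i)] If $A\subset A'$, then $\log\frac{N(A')}{N(A)}\le\log\frac{|A'|}{|A|}+\zeta$, where $\|\zeta\|_{L^2(\nu)}=O(1)$.
\item[(ii)] If entropies are computed conditionally on $y\in\cE$, then
$$
\nu(\cE)\big(\Ent_A(x|\cF)-\Ent_{A'}(x|\cF)\big)=\int_\cE\log\frac{N(A')}{N(A)}\,d\nu+O(1).
$$
\item[(iii)] Let $A\subset A'$ be balls. Given $y\in\cE$, $\cF$ and the $A'$-cell of $x$, the $A$-cell of $x$ has probability $e^{\zeta}N(A)/N(A')$, where $\mathbb E(|\zeta|1_\cE)=O(1)$.
\end{enumerate}
\end{Lemma}

\begin{proof}
In the chart, $\exp(x)\exp(w)x^0$ is the point $x+w+O(\|x\|\|w\|)$, and $\exp(-x)\exp(x+w)x^0$ is the point $w+O(\|x\|\|w\|)$. Admissibility therefore gives constants $c,C$ with
\begin{equation}\label{eq:sand}
x+cA\subset\exp(x)\exp(A)x^0\subset x+CA.
\end{equation}
Let $n(A)$ be the number of points of $\omega(y')\cap B(R)$ in the $A$-cell of $x$. By \eqref{eq:palm}, the expectation of $f/n(A)$, for a function $f$ of $y'$ and the cell, is the $\mu$-mean of the sum of $f$ over occupied cells, divided by $Vm(B(R))$. The same computation gives
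$$
\mathbb E\,\frac{n(A')}{n(A)}\ll\frac{|A'|}{|A|}\quad(A\subset A'),\qquad\mathbb E\,\frac{N(A)}{n(A)}\ll1.
$$
For the first bound, an $A'$-cell meets $O(|A'|/|A|)$ of the $A$-cells. For the second, \eqref{eq:sand} shows that each point of $\omega(y')$ is counted for boundedly many cells, and lies in $B(R-O(1))$. By \eqref{eq:sand} again, $N(A)\ge n(c'A)$ for a constant $c'$, so $\mathbb E\,n(A)/N(A)\ll1$. Thus $\log(N(A)/n(A))$ has exponential tails, and (i) follows.

Given $y\in\cE$ and $\cF$, the point $x$ is uniform on the set of $w\in\omega(y')\cap B(R)$ with $\exp(-w)y'\in\cE$. Let $n_\cE(A)\le n(A)$ be the number of these $w$ in the cell of $x$. Then $\mathbb E\big(1_\cE\,n(A)/n_\cE(A)\big)\le1$. The difference of entropies in (ii) is the conditional mean of $\log(n_\cE(A')/n_\cE(A))$, and the probability in (iii) is $n_\cE(A)/n_\cE(A')$. Both claims follow.
\end{proof}

By (i), multiplying the radii of a box by bounded factors changes $\log N$ by $O(1)$ in $L^2(\nu)$. In particular, translation of $y$ by a fixed $h\in H$ changes $\log N(L)$ by $O_h(1)$ in $L^2(\nu)$; to stay in the chart, first increase $L$ by a constant. By (ii) and the submodularity of entropy, admissible boxes in a common basis satisfy
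\begin{equation}\label{eq:super}
\int_\cE\log\frac{N(A\cap A')\,N(A+A')}{N(A)\,N(A')}\,d\nu\ge-O(1),
\end{equation}
as long as their intersection and sum are admissible too. Here $A+A'$ denotes the smallest box in that basis containing both.

\begin{Lemma}\label{l:sep}
There are $C_1,C_2\ge1$, depending only on $(G,H)$, such that for all $R\ge R_0$ and all large $M$,
$$
\nu\big(N(R+C_1\log M)>1\big)\le C_2\big(\nu(N(R)>M)+M^{-1}\big).
$$
\end{Lemma}

\begin{proof}
Choose a product $u(t)=u_1(t_1)\cdots u_l(t_l)$ of one-parameter unipotent subgroups which is Zariski dense in $H^+$, and let $t$ be uniform in the unit ball. For $w\ne0$, irreducibility shows that $P_1u(t)w$ is a nonzero polynomial in $t$ of bounded degree. By compactness its size is $\gg\|w\|$. Since $\chi_1\ge1$, the sublevel estimate for polynomials gives $c>0$ such that $h=a_su(t)$ satisfies
$$
\mathbb P\big(\|hw\|<e^{s/2}\|w\|\big)\ll e^{-cs}.
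$$
Take $s=(2/c)\log M$, and fix a constant $\kappa$ with $\|h^{\pm1}\|\le e^{\kappa s}$ on $\rr$.

Let $\rho(y)$ be the maximum of $\rho_0=R+\kappa s$ and of the numbers $-\log\|w\|$, where $w\ne0$ runs over the points of $\omega(y)$ in $B(R)$. Every point of $\omega(hy)$ in $B(\rho_0)$ is $hw$ for a point $w$ of $\omega(y)$ in $B(R)$, and symmetrically. Hence $|\rho(hy)-\rho(y)|\le\kappa s$. Since $\rho(hy)$ and $\rho(y)$ have the same law, their difference has mean zero.

Outside an event of probability $\eta\ll\nu(N(R)>M)+M^{-1}$, every nonzero point of $\omega(y)$ in $B(R)$ is expanded by a factor at least $e^{s/2}$. In that case $\rho(hy)\le\max(\rho_0,\rho(y)-s/2)$. Comparing the positive and negative parts of the difference gives $\nu(\rho\ge\rho_0+s)\le(2\kappa+1)\eta$.
\end{proof}

\section{An entropy dichotomy}

Fix a sequence $s_n\to\infty$. A \emph{system} on a finite-dimensional $F$-vector space $\vv$ is a sequence of uniformly bounded random vectors $Z_n\in\vv$ together with $\sigma$-algebras $\cF_n$, such that $Z_n$ takes finitely many values given $\cF_n$. For a subspace $\mm\subset\vv^*$, record to precision $e^{-s_n}$ the values at $Z_n$ of a basis of $\mm$. Let $f_n(\mm)$ be the entropy of this record given $\cF_n$, divided by $s_n$. Changing the basis, or moving $Z_n$ by $O(e^{-s_n})$, changes $f_n(\mm)$ by $o(1)$. Entropy is submodular:
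\begin{equation}\label{eq:sub}
f_n(\mm+\nn)+f_n(\mm\cap\nn)\le f_n(\mm)+f_n(\nn)+o(1).
\end{equation}
A system on $\rr$ is \emph{invariant} if $f_n(h\mm)-f_n(\mm)\to0$ for all $\mm$ and all $h\in H^+$.

\begin{Lemma}\label{l:semi}
In an invariant system, every $\mm\subset\rr^*$ satisfies
$$
\liminf_n\Big(f_n(\mm)-\frac{\dim\mm}{d}f_n(\rr^*)\Big)\ge0.
$$
\end{Lemma}

\begin{proof}
Let $f(\mm)$ be the limit of this expression along a nonprincipal ultrafilter. The function $f$ is bounded, submodular and $H^+$-invariant, and it vanishes at $0$ and $\rr^*$. Suppose that $\inf f=-c<0$. Let $l$ be the largest dimension in which this infimum is approached; then $0<l<d$. Choose $\eta>0$ with $f\ge-c+3\eta$ in all higher dimensions. Take $\mm$ of dimension $l$ with $f(\mm)<-c+\eta$, and take $h$ with $h\mm\ne\mm$. Then
$$
f(\mm+h\mm)\le2f(\mm)-f(\mm\cap h\mm)<-c+2\eta,
$$
a contradiction.
\end{proof}

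Fix $\theta\ge0$. Call $\mm$ \emph{tight} if $f_n(\mm)\to\theta\dim\mm$. Call a system \emph{semistable} if $\vv^*$ is tight and $\liminf f_n(\mm)\ge\theta\dim\mm$ for all $\mm$. By \eqref{eq:sub}, \emph{sums and intersections of tight subspaces of a semistable system are tight}. From now on we drop the index $n$ from random vectors.

\begin{Lemma}\label{l:glue}
Let $Z_i\in\vv_i$, $i=1,2$, be semistable systems with the same $\cF_n$. Let $\pi_i:\vv_i\to\ww$ be linear surjections with $\pi_i^*\ww^*$ tight. Suppose that the $e^{-s_n}$-cells of $\pi_1Z_1$ and $\pi_2Z_2$ have the same law given $\cF_n$. Couple $Z_1,Z_2$ so that these cells coincide, and so that $Z_1,Z_2$ are independent given this cell and $\cF_n$. Then, up to an error $O(e^{-s_n})$, the pair $(Z_1,Z_2)$ is a semistable system on the fibre product $\vv=\vv_1\times_\ww\vv_2$.
\end{Lemma}

\begin{proof}
We have $\vv^*=\vv_1^*+\vv_2^*$ and $\vv_1^*\cap\vv_2^*=\ww^*$. If $\ww^*\subset\nn\subset\vv_2^*$, conditional independence gives
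$$
f_n(\vv_1^*+\nn)=f_n(\vv_1^*)+f_n(\nn)-f_n(\ww^*)+o(1)\ge\theta\dim(\vv_1^*+\nn)-o(1).
$$
For $\nn=\vv_2^*$ this is an asymptotic equality, so $\vv^*$ is tight. For any $\mm\subset\vv^*$, the space $\mm+\vv_1^*$ has the form $\vv_1^*+\nn$. By \eqref{eq:sub},
$$
f_n(\mm)\ge f_n(\mm\cap\vv_1^*)+f_n(\mm+\vv_1^*)-f_n(\vv_1^*)-o(1)\ge\theta\dim\mm-o(1).\qedhere
$$
\end{proof}

\begin{Prop}\label{p:dich}
Let $Z$ be an invariant system on $\rr$ with $f_n(\rr^*)\to\theta d$, and let $b>0$. Assume that:
\begin{enumerate}
\item[(a)] the annihilators of all $W_j$ and $W_j'$ are tight;
\item[(b)] for all rational $r\in[0,1]$ and all $\eta>0$, with probability tending to one, the $B(rs_n)$-cell of $Z$ has conditional probability at most $e^{-(br-\eta)s_n}$.
\end{enumerate}
Then $\theta d\ge\min(2b,d)$.
\end{Prop}

\begin{proof}
The system is semistable by Lemma \ref{l:semi}. For linear vector expressions $A_1,A_2,\dots$ in the variables of a system, write $[A_1,A_2,\dots]$ for the span of the forms $\xi(A_i)$, $\xi\in\rr^*$. By (a), invariance and closure under sums and intersections,
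\begin{equation}\label{eq:P}
[PZ]\text{ and }[(1-P)Z]\text{ are tight for }P=hP_jh^{-1},\quad h\in H^+.
\end{equation}

\emph{Step 1: a coupling with small difference.} Put $W=W_1$ and $W'=W_1'$. Use Lemma \ref{l:glue} to glue a copy $Z_1$ to $Z$ over $\rr/W$, and then a copy $Z'$ to $Z_1$ over $\rr/W'$. Up to negligible errors, $Z_1-Z\in W$ and $Z'-Z_1\in W'$. Since $\rr=W\oplus W'$, the resulting system is parametrized by $(Z,Z')\in\rr\oplus\rr$.

For $h\in H^+$ near the identity, $hW'$ is a complement of $W$. Therefore the tight space $(hW')^\perp(Z)+(hW')^\perp(Z_1)$ equals
$$
(hW')^\perp(Z)\oplus[Z_1-Z].
$$
By irreducibility, finitely many such $hW'$ span $\rr$. Intersecting over them shows that $[Z_1-Z]$ is tight. In the same way $[Z'-Z_1]$ is tight. Hence so is their sum $[Z-Z']$.

\emph{Step 2: a ring.} Let
$$
\mathcal R=\{Q\in\operatorname{End}_F(\rr):[Z-QZ']\text{ is tight}\}.
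$$
It contains $0$ and $1$. It contains each $P$ in \eqref{eq:P}, because
$$
[P(Z-Z')]=[PZ,PZ']\cap[Z-Z'],\qquad[Z-PZ']=[(1-P)Z,\,P(Z-Z')].
$$
Glue a second copy $(Z'',Z')$ of $(Z,Z')$ over $Z'$. This gives a semistable system on $\rr^3$, in which $[Z''-QZ']$ is tight exactly when $Q\in\mathcal R$. For $Q,Q'\in\mathcal R$, the following spaces are tight, in turn:
\begin{align*}
[Z-QZ'']&=[Z-QZ',\,Z''-Z']\cap[Z,Z''],\\
[Z-QQ'Z']&=[Z-QZ'',\,Z''-Q'Z']\cap[Z,Z'],\\
[Z-Z''-QZ']&=[Z-QZ',\,Z'']\cap[Z-Z'',\,Z'],\\
[Z-(Q+Q')Z']&=[Z-Z''-QZ',\,Z''-Q'Z']\cap[Z,Z'],\\
[Z''+QZ']&=[Z-Z''-QZ',\,Z]\cap[Z'',Z'].
\end{align*}
The third line uses the first with $Q=1$. So $\mathcal R$ is a ring.

In particular $\mathcal R$ contains $\Ad(h)d\lambda=\sum_j\chi_jhP_jh^{-1}$ for all $h\in H^+$. The element $d\lambda$ has a nonzero component in every simple ideal of $\h^+$. Hence, for large $l$, the map $(h_1,\dots,h_l)\mapsto\sum_i\Ad(h_i)d\lambda$ into $\h^+$ is a submersion at some point. It follows that $\mathcal R$ contains the image of a neighbourhood of $0$ in $\h^+$. Taking products and sums, we see that $\mathcal R$ contains a ball about $0$ in the associative algebra $\mathcal A\subset\operatorname{End}_F(\rr)$ generated by $\h^+$.

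\emph{Step 3: random projections.} Let $Q$ be uniform in a small ball of $\mathcal A$ contained in $\mathcal R$, and put $\delta=e^{-s_n}$. By irreducibility $\mathcal Aw'=\rr$ for $w'\ne0$, and the map $Q\mapsto Qw'$ is uniformly surjective for $\|w'\|=1$. Consequently
\begin{equation}\label{eq:trans}
\mathbb P_Q\big(\|w-Qw'\|\le C\delta\big)\ll_C\big(\delta/\|(w,w')\|\big)^d.
\end{equation}
(When $\|w\|>2\|w'\|$, the event forces $\|(w,w')\|\ll\delta$ and the bound is trivial.)

Since $[Z]$, $[Z']$ and $[Z,Z']$ are tight, the conditional mutual information of $Z$ and $Z'$ is $o(s_n)$ at precision $\delta$, and hence at every coarser precision. The information density has this mean, and its negative part has bounded mean, so it is $o(s_n)$ in probability.

Fix $\eta>0$ and an integer $l$. By (b) for $Z$ and $Z'$, with probability tending to one, the $\delta^r$-cell of $(Z,Z')$ has conditional probability at most $\delta^{2br-\eta}$ for every $r\in\{0,1/l,\dots,1\}$. Let $p$ be the restriction of the conditional law of $(Z,Z')$ to this event. It gives mass $O(\delta^{2br-\eta})$ to every ball of radius $\delta^r$. Consider the $p\otimes p$-measure of the pairs whose images under $(w,w')\mapsto w-Qw'$ lie in the same $\delta$-cell. By \eqref{eq:trans}, its mean over $Q$ is
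$$
\ll\sum_r\delta^{2br-\eta}\,\delta^{d(1-r-1/l)}\ll_l\delta^{\min(2b,d)-\eta-d/l}.
$$
Entropy is at least minus the logarithm of the collision probability. By Jensen's inequality,
$$
\mathbb E_Q\,f_n([Z-QZ'])\ge\min(2b,d)-\eta-d/l-o(1).
$$
The left side tends to $\theta d$ by bounded convergence, because $Q\in\mathcal R$. Let $\eta\to0$ and $l\to\infty$.
\end{proof}

\section{Absence of clusters}\label{s:cl}

Let $\ell$ and $s$ be large, with $s/\ell$ below a small constant. We apply Lemma \ref{l:cells} with $\ell/2$ in place of $R$; all boxes below are then admissible. For a subspace $W\subset\rr$, fix a basis of $\rr$ extending a basis of $W$, using weight vectors when $W$ is a sum of weight spaces. Let $C_W(\ell,s)$ be the box with radii $e^{-\ell}$ along $W$ and $e^{-\ell-s}$ in the other directions. Put
$$
\Delta(W;\ell,s)=\log\frac{N(\ell)}{N(C_W(\ell,s))}-\frac{\operatorname{codim}W}{d}\log\frac{N(\ell)}{N(\ell+s)}.
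$$
By Lemma \ref{l:cells}(i), both logarithms are $O(s)$ in $L^2(\nu)$.

Consider a sequence of processes, with Palm measures $\nu_n$ and parameters $\ell_n,s_n\to\infty$. Call a sequence of events $\cE_n$ \emph{almost invariant} if $\nu_n(\cE_n\triangle h\cE_n)\to0$ for every $h\in H^+$. Suppose that this holds and that $\liminf\nu_n(\cE_n)>0$. Condition on $y\in\cE_n$. Let $\cF_n$ be generated by $\cF$ and the $B(\ell_n)$-cell of $x$. Let $Z_n$ be the position of $x$ in that cell, rescaled to unit size. We call this the system \emph{attached to} $\cE_n$. Lemma \ref{l:cells}(ii) gives
\begin{equation}\label{eq:att}
f_n(W^\perp)=\frac1{s_n\nu_n(\cE_n)}\int_{\cE_n}\log\frac{N(\ell_n)}{N(C_W(\ell_n,s_n))}\,d\nu_n+o(1).
\end{equation}
For fixed $h$, the boxes $hC_W$ and $C_{hW}$ agree up to bounded factors. The invariance of $\nu_n$ and the almost invariance of $\cE_n$ therefore show that the attached system is invariant. By Lemma \ref{l:semi},
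\begin{equation}\label{eq:pos}
\int_{\cE_n}\Delta(W;\ell_n,s_n)\,d\nu_n\ge-o(s_n).
\end{equation}
This holds for every almost invariant sequence, since along a subsequence with $\nu_n(\cE_n)\to0$ it follows from the $L^2$ bound.

Next we compare a ball with a stretched box. Put $\ell_j=\ell-\chi_js$, so that $A=a_sB(\ell)$ has radius $\asymp e^{-\ell_j}$ along $E_j$. The boxes $A_j=A+B(\ell_j)$ decrease from $A_1=B(\ell_1)$ to $A_k=A$, and
$$
A_{j+1}+B(\ell_j)=A_j,\qquad A_{j+1}\cap B(\ell_j)=C_{W_j}(\ell_j,\ell_{j+1}-\ell_j).
$$
Apply \eqref{eq:super} to $A_{j+1}$ and $B(\ell_j)$, and sum over $j$. For every event $\cE$ we obtain
\begin{multline}\label{eq:slice}
\int_\cE\Big(\sum_j\frac{m_j}d\log\frac{N(\ell_j)}{N(\ell)}-\log\frac{N(a_sB(\ell))}{N(\ell)}\Big)d\nu\\
\ge\sum_{j<k}\int_\cE\Delta(W_j;\ell_j,\ell_{j+1}-\ell_j)\,d\nu-O(1).
\end{multline}
The same argument with $a_s^{-1}$ gives the analogous inequality for the spaces $W_j'$. Finally, $N(a_sB(\ell))$ and $N(\ell)$ have the same law, and the logarithm of their ratio is integrable. Hence
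\begin{equation}\label{eq:zero}
\int\log\frac{N(a_sB(\ell))}{N(\ell)}\,d\nu=0.
\end{equation}

\subsection*{Proof of Theorem \ref{th:cluster}}
Take $C_0=C_2+1$, and suppose that the theorem fails for fixed $R,\epsilon$ along a sequence of processes with $M_n\to\infty$. Put $T_n=\log M_n$ and
$$
U_n(t)=\frac1{T_n}\log\frac{N(R)}{N(R+tT_n)},\qquad t\ge0.
$$
By Lemma \ref{l:cells}(i), we may pass to a subsequence along which the finite-dimensional distributions and means of $U_n$ converge to those of a random function $U$. This function is nondecreasing and $d$-Lipschitz, and $U(0)=0$. We claim that
\begin{equation}\label{eq:profile}
U(t)=d\min(t,t_*)\quad\text{for a random }t_*\in[0,\infty].
\end{equation}
By Fubini's theorem, almost every $t>0$ has the property that $U$ is almost surely differentiable at $t$. Fix such a $t$, and put $\ell_n=R+tT_n$. The mean $\varphi=\mathbb EU$ is also differentiable at $t$.

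\emph{Step 1: $U'(t)\in\{0,d\}$ almost surely.} We first show that, for $W=W_j$ and $W=W_j'$,
\begin{equation}\label{eq:eq}
\limsup_n\frac1{T_n}\int\Delta(W;\ell_n,\sigma T_n)\,d\nu_n\le o(\sigma)\qquad(\sigma\to0).
\end{equation}
Put $\sigma'=\sigma/(\chi_j-\chi_{j+1})$ and $t'=t+\chi_j\sigma'$. Apply \eqref{eq:slice} with $\cE$ the whole space, $\ell=R+t'T_n$ and $s=\sigma'T_n$. The $j$-th term on the right is the integral in \eqref{eq:eq}, and the other terms are at least $-o(T_n)$ by \eqref{eq:pos}. By \eqref{eq:zero}, the left side divided by $T_n$ tends to
$$
\varphi(t')-\sum_i\frac{m_i}d\varphi(t'-\chi_i\sigma').
$$
This is $o(\sigma)$, by \eqref{eq:mean} and the differentiability of $\varphi$ at $t$. The spaces $W_j'$ are treated using $a_s^{-1}$.

Suppose that $0<U'(t)<d$ with positive probability. Choose $0<b<b'<\min(2b,d)$, neither of them an atom of $U'(t)$, with $\mathbb P(b<U'(t)<b')>0$. By a diagonal argument, there are a further subsequence and numbers $s_n\to\infty$, $s_n=o(T_n)$, with two properties. First, $\int\Delta(W;\ell_n,s_n)\,d\nu_n\le o(s_n)$ for all $W_j$ and $W_j'$. Second, the variables
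$$
D_n(r)=\frac1{s_n}\log\frac{N(\ell_n)}{N(\ell_n+rs_n)},\qquad r\in\Q\cap[0,1],
$$
converge jointly in law to $rU'(t)$.

The events $\cE_n=\{b<D_n(1)<b'\}$ and their complements are almost invariant, because a fixed $h$ changes $D_n(1)$ by $o(1)$ in mean. Applying \eqref{eq:pos} to both gives
$$
\int_{\cE_n}\Delta(W;\ell_n,s_n)\,d\nu_n=o(s_n)\qquad(W=W_j,\,W_j').
$$
By \eqref{eq:att}, the system attached to $\cE_n$ satisfies hypothesis (a) of Proposition \ref{p:dich}, with
$$
\theta d=\mathbb E\big(U'(t)\mid b<U'(t)<b'\big)\le b'.
$$
It satisfies (b) by Lemma \ref{l:cells}(iii), since $D_n(r)-rD_n(1)\to0$ in probability. Hence $b'\ge\min(2b,d)$, a contradiction.

\emph{Step 2: stretching changes individual counts negligibly.} For $\sigma/t$ below a small constant, put
$$
e(\sigma)=\limsup_n\frac1{T_n}\int\Big|\log\frac{N(a_{\sigma T_n}B(\ell_n))}{N(\ell_n)}\Big|\,d\nu_n.
$$
Invariance of $\nu_n$ under $a_s$ and the triangle inequality show that $e$ is subadditive. Fix $\kappa>\max_j|\chi_j|$, and write $s=\sigma T_n$. The boxes $B(\ell_n)$ and $a_sB(\ell_n)$ have equal volume, and both lie between $B(\ell_n+\kappa s)$ and $B(\ell_n-\kappa s)$. Let $A$ be either of them, and put
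$$
J=\log\frac{N(\ell_n-\kappa s)}{N(\ell_n+\kappa s)}.
$$
Then $\log(N(A)/N(\ell_n+\kappa s))$ lies in $[0,J]$. By Lemma \ref{l:cells}(i), it also lies in $[J-d\kappa s,\,d\kappa s]$, up to $O(1)$ in mean. Therefore
$$
e(\sigma)\le\mathbb E\min(J_\sigma,\,2d\kappa\sigma-J_\sigma),\qquad J_\sigma=U(t+\kappa\sigma)-U(t-\kappa\sigma).
$$
By Step 1 and bounded convergence, $e(\sigma)=o(\sigma)$. Since $e(\sigma)\le i\,e(\sigma/i)$ for all integers $i\ge1$, we conclude that $e(\sigma)=0$.

\emph{Step 3: $U$ is concave.} Consider events $\cE_n$ requiring finitely many values of $U_n$ to lie in a continuity set of their limit law. Such a sequence is almost invariant. Insert it in \eqref{eq:slice}, divide by $T_n$, and use \eqref{eq:pos} and Step 2. We find that
\begin{equation}\label{eq:conc}
U(t)-\sum_j\frac{m_j}d\,U(t-\chi_j\sigma)
\end{equation}
has nonnegative integral over each of the limiting events. Hence it is almost surely nonnegative. By continuity, this holds almost surely for all $t>0$ and all small $\sigma/t$ simultaneously. Mollify $U$ and expand \eqref{eq:conc} to second order in $\sigma$. By \eqref{eq:mean}, every mollification has nonpositive second derivative, so $U$ is concave. Together with Step 1, this proves \eqref{eq:profile}.

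\emph{Conclusion.} Let $0\le t\le1/d$. By \eqref{eq:profile}, $U(C_1)-U(t)=\max(0,U(C_1)-dt)$. On the event that $N(R)\le M_n$ and $N(R+C_1T_n)=1$, we have
$$
U_n(C_1)\le1,\qquad T_n^{-1}\log N(R+tT_n)=U_n(C_1)-U_n(t).
$$
Lemma \ref{l:sep} bounds the probability of the complementary event, so
$$
\nu_n\big(N(R+tT_n)>M_n^{1-dt+\epsilon/2}\big)\le C_0\,\nu_n(N(R)>M_n)+o(1).
$$
Use this for finitely many $t$, including $0$ and $1/d$, with gaps at most $\epsilon/(4d)$. Since $N(L)$ is monotone, the inequality of the theorem follows for all $L\ge R$ and all large $n$. This contradiction completes the proof. \qed

\section{Closed orbits}

Let $(G_v,H_v)$, $v\in S$, be finitely many pairs satisfying (I). Consider a point process on $\prod_vG_v/H_v$, invariant under $\prod_vG_v$, such that each $\omega(y)$ projects injectively to every factor. For $L=(L_v)$ put
$$
A(L)=\prod_v\exp(B_v(L_v))x_v^0,\qquad N(L)=|\omega\cap A(L)|,\qquad|L|=\sum_vd_vL_v.
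$$
A scalar denotes the vector with all coordinates equal to it. Let $\pi_0$ be the representation on the functions of mean zero in $L^2(\Upsilon)$.

\begin{Prop}\label{p:cover}
There is $\eta_0>0$, depending only on the pairs, with the following property. Fix $\Upsilon$, and suppose that $\|\pi_0(\beta)\|<1$ for some compactly supported probability measure $\beta$ on one of the $H_v$. Given $\epsilon,C>0$, there is $c>0$ such that every process on $\Upsilon$ with sufficiently large intensity $V$ and with
\begin{equation}\label{eq:tight}
\nu(N(R_0)>CV)\le\eta_0
\end{equation}
satisfies
$$
\mu(\omega\cap A(L)=\emptyset)\le V^{-c}\quad\text{whenever }L_v\ge R_0\text{ and }|L|\le(1-\epsilon)\log V.
$$
\end{Prop}

\begin{proof}
Put $L'=L+\gamma\log V$, where $\gamma\gg\epsilon$ is chosen so that $|L'|=\log V$. Choose a constant $c_1$ so that, in each factor and for all $l\ge R_0$,
$$
\exp(x)\exp(B(l+c_1))x^0\subset\exp(B(l))x^0\quad\text{for }x\in B(l+c_1).
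$$
Order the places as $v_1,\dots,v_i$. Let $L^j-2jc_1$ have coordinates $L'_v$ at the first $j$ places, and $R_0$ at the others. For a small $\epsilon_1>0$, put
$$
M_0=V^{1+\epsilon_1},\qquad M_j=M_{j-1}^{1+\epsilon_1}e^{-d_{v_j}L'_{v_j}}.
$$
Then $M_j\ge V^{\epsilon_1}$ for all $j$, and $M_i\le V^{O(\epsilon_1)}$. We claim that for large $V$,
\begin{equation}\label{eq:ind}
\nu(N(L^j)>M_j)\ll\nu(N(L^{j-1})>M_{j-1})+\epsilon_1,
\end{equation}
with a constant depending only on the pairs.

Let $v=v_j$, and let $A'$ be the product of the factors of $A(L^{j-1}+c_1)$ at the other places. Keep the points of $\omega$ whose other coordinates lie in $A'$, and project them to $G_v/H_v$. This is a $G_v$-invariant process. Its Palm measure is the law of $\exp(x')y$, where $x'$ is uniform in $A'$ and $y$ has law $\nu$. Its count at the scale $L^{j-1}_v$ is at most $N(L^{j-1})(y)$. Its count at the scale $L^j_v$ is at least $N(L^j)(y)$ whenever $x'$ lies in the corresponding product for $L^j$, and this has probability bounded below. So \eqref{eq:ind} follows from Theorem \ref{th:cluster}.

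If $\eta_0$ and $\epsilon_1$ are small, then \eqref{eq:tight} and \eqref{eq:ind} give $\nu(N(L^i)\le M_i)\ge1/2$. Put $A=A(L^i+c_1)$. Call $x\in\omega(y)\cap A$ good if $N(L^i)\le M_i$ at $\exp(-x)y$. By \eqref{eq:palm}, the mean number of good points is at least $Vm(A)/2\gg1$. If a good point exists, then $|\omega(y)\cap A|\le M_i$. Since $A\subset A(L')$, the event $\cE'=\{\omega\cap A(L')\ne\emptyset\}$ satisfies
$$
\mu(\cE')\gg V^{-O(\epsilon_1)}.
$$

Let $\cE=\{\omega\cap A(L)=\emptyset\}$ and $l=\lfloor c_2\epsilon\log V\rfloor$, where $c_2>0$ is small in terms of the support of $\beta$. For $h$ in the support of $\beta^{*l}$ we have $hA(L')\subset A(L)$, so $h\cE'$ is disjoint from $\cE$. Therefore
$$
\mu(\cE)\mu(\cE')\le\|\pi_0(\beta)\|^{l}\big(\mu(\cE)\mu(\cE')\big)^{1/2}.
$$
Thus $\mu(\cE)\ll\|\pi_0(\beta)\|^{2l}V^{O(\epsilon_1)}$. It remains to take $\epsilon_1$ small in terms of $\epsilon$ and $\beta$.
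\end{proof}

We apply this in two settings. In the first, $\Upsilon=G/\Gamma$ is as in Theorem \ref{th:orbit}, and $G_v=G$. In the second, $\Upsilon={\rm G}(\A)/{\rm G}(K)$, and $G_v={\rm G}(K_v)$ with $v\in S$. We need two known results.

\begin{Theorem}\label{th:known}
In both settings the following hold.
\begin{enumerate}
\item[(a)] There is $l$ such that $\|\pi_0(\beta)\|\le\|\mathrm{reg}(\beta)\|^{1/l}$ for all probability measures $\beta$ on $G_v$, where $\mathrm{reg}$ is the regular representation of $G_v$.
\item[(b)] For every $\eta>0$ there is a compact set $\Upsilon_\eta\subset\Upsilon$ with the following property. Let $y\in\Upsilon$, and let $U\subset G_v$ be a one-parameter unipotent subgroup. Either the $U$-orbit of $y$ visits $\Upsilon_\eta$ with lower density at least $1-\eta$, or $U$ lies in one of countably many proper parabolic subgroups of $G_v$ determined by $y$.
\end{enumerate}
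\end{Theorem}

For (a), a dense set of matrix coefficients of $\pi_0$ lies in some $L^p(G_v)$ with $p<\infty$, by \cite{Bek,Cow} in the first setting and \cite{Clo}, \cite[\S3]{GMO} in the second. The inequality is then the transfer principle of \cite{Nev}. For (b), see \cite{Dan,DM} and \cite[\S7]{GO}. The adelic case reduces to the $S$-arithmetic one by strong approximation.

\begin{Lemma}\label{l:check}
Suppose that $(G_v,H_v)$ satisfies {\rm(I)}.
\begin{enumerate}
\item[(i)] The algebra $\h^+$ centralizes no nontrivial cocharacter of $G_v$.
\item[(ii)] Some compactly supported probability measure $\beta$ on $H^+$ has $\|\pi_0(\beta)\|<1$.
\item[(iii)] Every $H^+$-invariant probability measure $\nu$ on $\Upsilon$ satisfies $\nu(\Upsilon_\eta)\ge1-\eta$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Let $\xi$ be the derivative of a cocharacter centralized by $\h^+$. As $\rr$ has no $\h^+$-invariant vectors, $\xi\in\h$. The diagonalizable operator $\ad\xi$ vanishes on $\h^+$, on the centre of $\h$, and on its anisotropic ideals. It is scalar on $\rr$ by irreducibility, and it has trace zero. Hence $\xi=0$, which proves (i). Part (ii) follows from Theorem \ref{th:known}(a), because $H^+$ is closed and nonamenable.

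A semisimple subalgebra of a parabolic subalgebra lies in a Levi factor. So by (i), $\h^+$ lies in no proper parabolic subalgebra. Choose $U\subset H^+$ with nontrivial projection to every simple factor. For each $y$, and almost every $h\in H^+$, the group $hUh^{-1}$ avoids the countably many parabolic subgroups attached to $y$. Equivalently, $U$ avoids those attached to $h^{-1}y$. By invariance and Fubini's theorem, the first alternative of Theorem \ref{th:known}(b) holds for $U$ and $\nu$-almost every $y$. Integrating and using Fatou's lemma gives (iii).
\end{proof}

\subsection*{Proof of Theorem \ref{th:orbit}}
Put $\omega(y)=\{gH:g^{-1}y\in Y\}$. This is a point process with intensity $V\asymp\vol(Y)$, and its Palm measure is the normalized volume on $Y$. Let $\Omega$ be a compact neighbourhood of the identity in $G$. For $u\in\Omega$,
$$
N(R_0)(y)\le|\omega(uy)\cap\Omega A(R_0)|.
$$
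Averaging over $u$ shows that $N(R_0)\ll V$ on the compact set $\Upsilon_{\eta_0}$. By Lemma \ref{l:check}, the hypotheses of Proposition \ref{p:cover} hold. Since $\omega(y)$ meets $A(L)$ exactly when $y\in\exp(B(L))Y$, the theorem follows. \qed

\section{Homogeneous varieties}

Write $g=(g_S,g^S)$ for $g\in{\rm G}(\A)$, and let $\A^S$ be the ring of adeles outside $S$. Let $\Omega=\prod_{w\notin S}\Omega_w$. Here $\Omega_w$ is the stabilizer of the standard lattice $O_w^n$ if $w$ is finite, and a compact symmetric neighbourhood of the identity otherwise. Let $\Omega_S$ be a compact neighbourhood of the identity in $G_S$.

\subsection*{Proof of Theorem \ref{th:cover}}
Let $\mathcal Z$ be the set of the $N$ points counted by $N_D(h)$, and put $\cB=\Omega\mathcal Z\subset{\rm X}(\A^S)$. Define
$$
\omega_\cB(g{\rm G}(K))=\{g_Sz:\ z\in{\rm G}(K)\mathcal Z,\ g^Sz\in\cB\}\subset\cO.
$$
This set is locally finite, since ${\rm X}(K)$ is discrete and closed in ${\rm X}(\A)$. It is $G_S$-equivariant, and it projects injectively to each factor of $\cO$.

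Its intensity $V=V(\cB)$ is finite. Indeed, let ${\rm H}_z$ be the stabilizer of $z\in\mathcal Z$. By Lemma \ref{l:check}(i), its identity component has no nontrivial $K$-split central torus, so ${\rm H}_z(\A)/{\rm H}_z(K)$ has finite volume \cite{Bor}. For compact $D_1\subset\cO$, the elements $g$ with $gz\in D_1\times\cB$ lie in the product of a compact set with ${\rm H}_z(\A)$. Unfolding the finitely many ${\rm G}(K)$-orbits gives the claim.

For $u\in\Omega_S\times\Omega$, the set $\omega_\cB(u{\rm G}(K))$ contains the $N$ points of $u_S\mathcal Z\subset\Omega_SD$. Hence $V\gg N$.

The intensity is subadditive in $\cB$ and is unchanged when $\cB$ is translated by ${\rm G}(\A^S)$. Boundedly many left translates of $\Omega$ cover $\Omega^2$, so $V(\Omega\cB)\ll V$. For $u\in\Omega_S\times\Omega$ we have $u_S\,\omega_\cB(y)\subset\omega_{\Omega\cB}(uy)$. Averaging over $u$ gives $N(R_0)\ll V$ on $\Upsilon_{\eta_0}$, uniformly in $\mathcal Z$. By Lemma \ref{l:check}, Proposition \ref{p:cover} applies, with constants independent of $\mathcal Z$.

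Define $L_v$ by $e^{-d_vL_v}=(c'\delta_v)^{r_v\dim{\rm X}}$, where $c'$ is a small constant. Then $|L|\le(1-\epsilon/2)\log V$ for large $N$. So the event $\cE=\{\omega_\cB\cap A(L)=\emptyset\}$ has measure $O(N^{-c})$.

Choose a compact set $\Omega'\subset G_S$ such that the map $g_S\mapsto g_S^{-1}x^0$ sends Haar measure on $\Omega'$ to a measure that is $\gg m$ on $D'$. Let $g\in\Omega'\times\Omega$ with $g{\rm G}(K)\notin\cE$, and put $x=g_S^{-1}x^0$. Then there is $z\in{\rm X}(K)$ with
$$
g_Sz\in A(L),\qquad z\in\Omega^2z_0\ \text{ in }{\rm X}(\A^S)\text{ for some }z_0\in\mathcal Z.
$$
The first condition gives $\|x_v-z\|_v\le\delta_v$ for $v\in S$, if $c'$ is small enough. The second gives $\|z\|_w=\|z_0\|_w$ at finite places $w\notin S$, and $\|z\|_w\ll\|z_0\|_w$ at infinite ones. Thus $z\in{\rm X}(O_T)$ and $\hgt(z)\ll h$.

Consequently, every $g\in\Omega'\times\Omega$ lying over an exceptional point $x\in D'$ maps into $\cE$. The map $\Omega'\times\Omega\to\Upsilon$ has fibres of bounded cardinality, so the exceptional set has measure $\ll\mu(\cE)$. Decreasing $c$ completes the proof. \qed

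\subsection*{Proof of Theorem \ref{th:K}}
Fix $\alpha'\in(\dim{\rm X},\alpha)$. The set ${\rm X}(O_T)\cap D$ is infinite, so $N_D(h)\to\infty$. There are arbitrarily large $h$ with
\begin{equation}\label{eq:h}
N_D(h)\,\psi_S(h)^{\alpha'}\ge1.
\end{equation}
Otherwise, listing the points of ${\rm X}(O_T)\cap D$ as $z_1,z_2,\dots$ by increasing height, we would have $\psi_S(\hgt(z_i))<i^{-1/\alpha'}$ for large $i$, and the series would converge.

For $h$ satisfying \eqref{eq:h}, put $N=N_D(h)$ and $\delta_v=\psi_v(h)N^{-\eta}$. If $\eta>0$ is small, the hypothesis of Theorem \ref{th:cover} holds with a fixed $\epsilon>0$. Let $D'\subset\cO$ be bounded. For all $x\in D'$ outside a set of measure $N^{-c}$, we obtain $z\in{\rm X}(O_T)$ with $\hgt(z)\le Ch$ and
$$
\|x_v-z\|_v\le\psi_v(h)N^{-\eta}\le\psi_v(Ch)\le\psi_v(\hgt(z)),\qquad v\in S.
$$
The middle inequality holds for large $N$ by regularity. Along a sequence of such $h$ the measures $N^{-c}$ tend to zero, so almost every $x\in D'$ has a solution for infinitely many terms of the sequence. Since $\delta_v\to0$, these solutions form an infinite set unless $x$ is rational. \qed

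\section{Hausdorff dimension}

We use the maximum of the local metrics on $\cO$. Uniformly on bounded sets, a small ball of radius $\rho$ has measure $\asymp\rho^{d_S}$, and $m$ is comparable to the $d_S$-dimensional Hausdorff measure. We can therefore use the mass transference principle of Beresnevich and Velani \cite[Th.~3]{BV}, in the local form given in \cite[\S5]{GGN2}. It states the following. Let $0<s<d_S$ and $\rho_i\to0$. If the limsup of the balls with centres $x_i$ and radii $\rho_i^{s/d_S}$ has full measure in $\cO$, then the limsup of the balls with centres $x_i$ and radii $\rho_i$ has infinite $s$-dimensional Hausdorff measure in every nonempty open subset of $\cO$.

\subsection*{Proof of Theorem \ref{th:J}}
If $\psi$ does not tend to zero, then $\mathcal W(\psi)$ has full measure by Theorem \ref{th:K}. Otherwise, fix $0<s<\alpha$ and put $\tilde\psi=\psi^{s/d_S}$. This function is regular, and $\tilde\psi_S=\psi^{s/\dim{\rm X}}$. Hence
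$$
\sum_{z\in{\rm X}(O_T)\cap D}\tilde\psi_S(\hgt(z))^{\tilde\alpha}=\infty\quad\text{for}\quad\tilde\alpha=\frac\alpha s\dim{\rm X}>\dim{\rm X}.
$$
By Theorem \ref{th:K}, $\mathcal W(\tilde\psi)$ has full measure. The mass transference principle shows that $\mathcal W(\psi)$ has dimension at least $s$ in every nonempty open subset of $\cO$. Letting $s\to\alpha$ completes the proof. \qed

\begin{thebibliography}{99}\small
\bibitem{AJ} E. Assing, S. Jana, On the spectral aspect density hypothesis and application, arXiv:2504.12150.
\bibitem{Bek} M. B. Bekka, On uniqueness of invariant means, Proc. Amer. Math. Soc. 126 (1998).
\bibitem{BH} T. B\'enard, W. He, Multislicing and effective equidistribution for random walks on some homogeneous spaces, preprint (2024); Effective Brascamp--Lieb inequalities, arXiv:2511.11091.
\bibitem{BCCT} J. Bennett, A. Carbery, M. Christ, T. Tao, The Brascamp--Lieb inequalities: finiteness, structure and extremals, Geom. Funct. Anal. 17 (2008).
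\bibitem{BV} V. Beresnevich, S. Velani, A mass transference principle and the Duffin--Schaeffer conjecture for Hausdorff measures, Ann. of Math. 164 (2006).
\bibitem{Bor} A. Borel, Some finiteness properties of adele groups over number fields, Publ. Math. IH\'ES 16 (1963).
\bibitem{Clo} L. Clozel, D\'emonstration de la conjecture $\tau$, Invent. Math. 151 (2003).
\bibitem{Cow} M. Cowling, Sur les coefficients des repr\'esentations unitaires des groupes de Lie simples, Lecture Notes in Math. 739 (1979).
\bibitem{Dan} S. G. Dani, On orbits of unipotent flows on homogeneous spaces II, Ergodic Theory Dynam. Systems 6 (1986).
\bibitem{DM} S. G. Dani, G. A. Margulis, Asymptotic behaviour of trajectories of unipotent flows on homogeneous spaces, Proc. Indian Acad. Sci. Math. Sci. 101 (1991).
\bibitem{EMV} M. Einsiedler, G. Margulis, A. Venkatesh, Effective equidistribution for closed orbits of semisimple groups on homogeneous spaces, Invent. Math. 177 (2009).
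\bibitem{FKMS} L. Fishman, D. Kleinbock, K. Merrill, D. Simmons, Intrinsic Diophantine approximation on quadric hypersurfaces, J. Eur. Math. Soc. 24 (2022).
\bibitem{FGN} M. Fr\k{a}czyk, A. Gorodnik, A. Nevo, Automorphic density estimates and optimal Diophantine exponents, preprint (2024).
\bibitem{GGN1} A. Ghosh, A. Gorodnik, A. Nevo, Diophantine approximation and automorphic spectrum, Int. Math. Res. Not. (2013).
\bibitem{GGN2} A. Ghosh, A. Gorodnik, A. Nevo, Metric Diophantine approximation on homogeneous varieties, arXiv:1205.4426; Compos. Math. 150 (2014).
\bibitem{GMO} A. Gorodnik, F. Maucourant, H. Oh, Manin's and Peyre's conjectures on rational points and adelic mixing, Ann. Sci. \'Ec. Norm. Sup\'er. 41 (2008).
\bibitem{GO} A. Gorodnik, H. Oh, Rational points on homogeneous varieties and equidistribution of adelic periods, Geom. Funct. Anal. 21 (2011).
\bibitem{JK} S. Jana, A. Kamber, Optimal Diophantine exponents for ${\rm SL}(n)$, arXiv:2211.05106.
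\bibitem{KT} N. Katz, T. Tao, Bounds on arithmetic projections, and applications to the Kakeya conjecture, Math. Res. Lett. 6 (1999).
\bibitem{Kau} R. Kaufman, On Hausdorff dimension of projections, Mathematika 15 (1968).
\bibitem{Lang} S. Lang, Report on diophantine approximations, Bull. Soc. Math. France 93 (1965).
\bibitem{Lin} Z. Lin, Polynomially effective equidistribution for certain unipotent subgroups in quotients of perfect Lie groups, arXiv:2511.15696.
\bibitem{LM} E. Lindenstrauss, A. Mohammadi, Polynomial effective density in quotients of $\mathbb H^3$ and $\mathbb H^2\times\mathbb H^2$, arXiv:2112.14562.
\bibitem{MO} A. Mohammadi, H. Oh, Isolations of geodesic planes in the frame bundle of a hyperbolic 3-manifold, arXiv:2002.06579.
\bibitem{MS} S. Mozes, N. Shah, On the space of ergodic invariant measures of unipotent flows, Ergodic Theory Dynam. Systems 15 (1995).
\bibitem{Nev} A. Nevo, Spectral transfer and pointwise ergodic theorems for semi-simple Kazhdan groups, Math. Res. Lett. 5 (1998).
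\bibitem{SS} A. Sanchez, J. Seong, An avoidance principle and Margulis functions for expanding translates of unipotent orbits, arXiv:2206.12019.
\bibitem{Sar} N. T. Sardari, The Siegel variance formula for quadratic forms, preprint (2019).
\bibitem{dS} N. de Saxc\'e, Groupes arithm\'etiques et approximation diophantienne, preprint (2020).
\bibitem{Wie} A. Wieser, Effective equidistribution of orbits under semisimple groups on congruence quotients, arXiv:2407.12760.
\bibitem{Wolf} J. A. Wolf, The geometry and structure of isotropy irreducible homogeneous spaces, Acta Math. 120 (1968).
\end{thebibliography}
\end{document}
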